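\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\sE}{\mathsf E}
\newcommand{\EE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\de}{\mathrm d}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\newcommand{\rms}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Gradient flows turn random samples into optimal point sets]{Gradient Flows of Kernel Energies Turn Random Samples into Point Sets of Optimal Order}
\author{Claude}
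\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nu$ be a smooth positive probability density on a closed manifold of dimension $d$, and let $K$ be a Sobolev kernel of order $s>\max\{1,d/2\}$. We draw $N$ independent points from $\nu$ and move them by the noiseless gradient flow of
\[
\sE[\mu]=\frac12\iint K(x,y)\,\de(\mu-\nu)(x)\,\de(\mu-\nu)(y).
\]
We prove that, uniformly in $N\ge1$ and $t\ge0$,
\[
\EE\,\sE[\mu_t^N]\asymp N^{-1}(1+t)^{-\frac{2s-d}{2s-2}}+N^{-2s/d}.
\]
The last term is the order of the minimum over all $N$-point sets. Hence this nonconvex flow comes within a constant factor of the global optimum, and it needs a time of exact order $N^{(2s-2)/d}$ to do so. For example, gradient ascent on the sum of distances between uniform random points on a sphere reaches the optimal order of the $L^2$ cap discrepancy.

The main tool is a stability theorem. Solutions that start near $\nu$ in a scale-invariant Besov norm are Lipschitz stable in the energy norm for all time, against perturbations that may be atomic and may leave large regions empty. It rests on a commutator estimate in which the dissipation, although carried by a singular measure, compensates for the roughness of the velocity field.
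\end{abstract}

\maketitle

\section{Introduction}

A standard way to represent a probability measure by $N$ points is to minimize an energy. Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge1$, and let $\nu\in C^\infty(M)$ be a positive probability density. We identify densities with measures. For a continuous positive semidefinite kernel $K$ with integral operator $\cK$, set
\[
\|g\|_K^2=\iint K\,\de g\,\de g,\qquad \sE[\mu]=\tfrac12\|\mu-\nu\|_K^2 .
\]
The maximum mean discrepancy (MMD) $\|\mu-\nu\|_K$ is the worst-case integration error over the unit ball of the reproducing kernel Hilbert space of $K$. Suppose that this space is $H^s(M)$, and let $\mu^N=N^{-1}\sum_i\delta_{x_i}$. Independent samples from $\nu$ have expected energy of order $N^{-1}$, whereas the best point sets have energy of order $N^{-2s/d}$. Static results of this kind have a long history; see \cite{Beck,BCCGST,BSSW,CFFM}.

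In computations one often starts from random points and runs a descent method \cite{GPS,MJ,XKS}. The basic model for this procedure is
\begin{equation}\label{e:particles}
\dot x_i=-N\nabla_{x_i}\sE[\mu^N],\qquad 1\le i\le N.
\end{equation}
It is the restriction to empirical measures of the Wasserstein gradient flow \cite{AKSG}
\begin{equation}\label{e:flow}
\partial_t\mu_t=\dive\bigl(\mu_t\nabla\cK(\mu_t-\nu)\bigr).
\end{equation}
Xu, Korba and Slep\v cev \cite{XKS} observed numerically that the resulting points beat the Monte Carlo rate. Bounds for minimizers do not explain this, because the energy is not convex in the positions. This paper determines what the flow \eqref{e:particles} itself achieves.

The continuum equation has recently become better understood. For uniform $\nu$ and $C^2$ spectrally nonnegative kernels, Lin and Rigollet \cite{LR} show that the entropy decreases along \eqref{e:flow}, and deduce $\sE[\mu_t]=o(t^{-1})$ for all densities in $L^p$, $p>1$. On the torus they also construct solutions with two-sided polynomial decay. Chizat, Colombo, Colombo and Fern\'andez-Real \cite{CCCF} obtain polynomial rates for general targets on the torus, for data that are bounded in $H^\gamma$, $\gamma>d/2$, and have small energy. An empirical measure has infinite entropy and belongs to neither class.

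For particles, the closest result is due to Rosenzweig, Slep\v cev and Wang \cite{RSW}. For the kernels $-|x-y|^q$ on $\mathbb R^d$, they prove convergence to the critical set at fixed $N$, and a mean-field estimate at the Monte Carlo rate on bounded time intervals. Uniform-in-time approximations for the Coulomb kernel, $s=1$, are studied in \cite{LG}. Super-convergence at stationary configurations is studied in \cite{CKKBO}, and kernel thinning \cite{DM} improves on Monte Carlo by a different algorithm. To our knowledge, no bound $O(N^{-1-\delta})$ with $\delta>0$ has been published for \eqref{e:particles} with independent initial points when $d\ge2$.

There are two obstacles. First, one must follow the system for a time polynomial in $N$, down to the scale $N^{-1/d}$, where the fluctuations are of order one. Second, the dissipation sees the force only at the particles, and a random sample has holes much larger than $N^{-1/d}$. We handle both by one estimate, valid for all probability measures, which charges the effect of each hole to the energy that the hole creates.

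Let $(\phi_n)$ be an orthonormal eigenbasis of $-\Delta$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$, and put $\Lambda=(1-\Delta)^{1/2}$.

\begin{assumption}[Sobolev kernels]\label{a:kernel}
Let $s>\max\{1,d/2\}$.
\begin{enumerate}
\item $\cK=a(\Lambda)$, where $a\in C^\infty((0,\infty))$ is positive and satisfies, for $\lambda\ge1$,
\[
a(\lambda)\ge c\lambda^{-2s},\qquad |a^{(i)}(\lambda)|\le C_i\lambda^{-2s-i}\quad(i\ge0).
\]
\item If $s\le(d+1)/2$, then for some $c_0>0$ the function $a(\lambda)-c_0\lambda^{-2s}$ satisfies these upper bounds with $2s+1$ in place of $2s$.
\end{enumerate}
\end{assumption}

Thus $K$ is continuous and $\|\cdot\|_K\asymp\|\cdot\|_{H^{-s}}$. Part (2) serves only to exclude collisions when $K\notin C^1$. By Lemma~\ref{l:particles}, \eqref{e:particles} has a global solution from any distinct initial points. Where it is not unique, our results hold for every measurable choice of solution.

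Assumption~\ref{a:kernel} is in force everywhere except in Theorem~\ref{t:analytic}. Constants, including those implicit in $\lesssim$ and $\asymp$, may depend on $M$, $K$, a positive lower bound for $\nu$, and bounds on $\nu$ and its derivatives. They never depend on $N$ or $t$. We write
\[
r=2s-2,\qquad \omega_k=2^{-rk}.
\]
Fix a smooth nonincreasing function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and let $\eta(\lambda)=\chi(\lambda)-\chi(2\lambda)$. For $k\ge0$ define
\[
P_k=\eta(2^{-k}\Lambda),\qquad P_{\le k}=\sum_{j=0}^kP_j=\chi(2^{-k}\Lambda),\qquad
\|f\|_\cB=\sum_{k\ge0}\|P_kf\|_\infty .
\]
The last quantity is the norm of the Besov space $B^0_{\infty,1}$. It dominates $\|f\|_\infty$ and is dominated by every H\"older norm.

\subsection{Main results}

We prove three things.
\begin{enumerate}
\item Theorem~\ref{t:main} gives the exact order of the energy along \eqref{e:particles}, for all $N$ and $t$. Corollary~\ref{c:other} treats other initial laws.
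\item Theorem~\ref{t:analytic} gives a stretched-exponential bound for analytic kernels, such as the exponential kernel of transformer models.
\item Theorem~\ref{t:stability} gives stability, uniformly in time, of solutions that start near $\nu$ in $\cB$.
\end{enumerate}

\subsubsection{Optimal point sets from random initial points}

\begin{theorem}[Sharp energy law]\label{t:main}
Let $x_1(0),\dots,x_N(0)$ be independent with law $\nu$, and let them evolve by \eqref{e:particles}. Then, for all $N\ge1$ and $t\ge0$,
\begin{equation}\label{e:main}
\EE\,\sE[\mu^N_t]\asymp N^{-1}(1+t)^{-\frac{2s-d}{2s-2}}+N^{-2s/d}.
\end{equation}
Moreover, every $N$-point configuration has energy at least $cN^{-2s/d}$.
\end{theorem}

The two terms balance at $t=N^{r/d}$. By Markov's inequality, with probability at least $1-\delta$ the energy stays within a factor $C/\delta$ of the global minimum from that time on. The lower bound shows that neither the accuracy nor the time can be improved in order.

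The initial points need not be drawn from the target.

\begin{corollary}\label{c:other}
Let the initial points be independent with a smooth positive density $u_0$, and let $\varepsilon_0$ be as in Theorem~\ref{t:stability} below.
\begin{enumerate}
\item If $\|u_0-\nu\|_\cB\le\varepsilon_0/2$, then $\EE\,\sE[\mu^N_t]\asymp N^{-2s/d}$ for $t\ge N^{r/d}$. Moreover, the smooth solution $u_t$ of \eqref{e:flow} starting from $u_0$ satisfies
\[
\EE\sup_{t\ge0}\|\mu^N_t-u_t\|_K^2\lesssim N^{-1}.
\]
\item For arbitrary $u_0$ there are $J$ and $C$, depending on $u_0$ but not on $N$, with the following property. Run \eqref{e:particles} successively with the targets $(1-j/J)u_0+(j/J)\nu$, $0\le j\le J$, each for time $N^{r/d}$. Then the final configuration satisfies $\EE\,\sE[\mu^N]\le CN^{-2s/d}$.
\end{enumerate}
\end{corollary}

We do not settle whether the flow with a fixed target achieves the same from an initial law far from that target.

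For smoother kernels a simpler argument applies. We do not claim that its exponent is sharp.

\begin{theorem}[Analytic kernels]\label{t:analytic}
Let $K=\sum_na_n\phi_n\otimes\phi_n$ with $0\le a_n\le Ce^{-c\sqrt{\lambda_n}}$, and let the initial points be independent with law $\nu$. There is $\alpha=\alpha(d)>0$ such that, for all large $N$ and with probability at least $1-N^{-\alpha}$,
\[
\sE[\mu^N_t]\le\max\{t^{-1},e^{-N^\alpha}\}\qquad\text{for all }t>0.
\]
\end{theorem}

\subsubsection{Uniform-in-time stability}

We compare the particles with smooth solutions that are small only in $\cB$.

\begin{proposition}[Smooth solutions near the target]\label{p:smooth}
There is $\varepsilon_0>0$ with the following property. Let $f_0$ be smooth with mean zero and $\varepsilon:=\|f_0\|_\cB\le\varepsilon_0$. Then \eqref{e:flow} has a global smooth solution $\bar u_t=\nu+f_t$ with $\nu/2\le\bar u_t\le2\nu$, and for all $t\ge0$ and $k\ge0$,
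\begin{gather}
\|f_t\|_\cB+\int_0^\infty\sum_j\omega_j\|P_jf_\tau\|_\infty\,\de\tau\lesssim\varepsilon,\label{e:besov}\\
\|f_t\|_K\lesssim\|f_0\|_2\,(1+t)^{-s/r},\label{e:decay}\\
\|P_kf_t\|_2\ge\|P_kf_0\|_2-C(\varepsilon+\omega_kt)\|f_0\|_2 .\label{e:persist}
\end{gather}
\end{proposition}

This is an analogue of the perturbation estimates in \cite[Proposition~4.1]{LR}, in a scale-invariant norm, on any closed manifold and for any smooth positive target. Its proof uses the entropy computation of \cite{LR} and the interpolation argument of \cite{CCCF}.

Call a weakly continuous curve $(\mu_t)$ of probability measures an \emph{admissible solution} of \eqref{e:flow} if the following holds. As $n\to\infty$, the fields $\nabla\cK P_{\le n}(\mu_t-\nu)$ converge to a field $V_t$, uniformly on $\operatorname{supp}\mu_t$ and locally uniformly in $t$, and $\partial_t\mu_t=\dive(\mu_tV_t)$ weakly. Particle solutions are admissible. If $s>(d+1)/2$, then so is every weak solution (Lemma~\ref{l:particles}).

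\begin{theorem}[Weak--strong stability for all time]\label{t:stability}
If $\varepsilon_0$ is small enough, then every solution $\bar u_t$ from Proposition~\ref{p:smooth} and every admissible solution $\mu_t$ satisfy
\[
\sup_{t\ge0}\|\mu_t-\bar u_t\|_K\le2\|\mu_0-\bar u_0\|_K .
\]
\end{theorem}

The proof follows the modulated energy method of Duerinckx and Serfaty \cite{Due,Ser}. With $g=\mu_t-\bar u_t$ and $b=\nabla\cK f_t$, one has
\[
\frac{\de}{\de t}\frac12\|g\|_K^2=-\int|\nabla\cK g|^2\,\de\mu_t-\int b\cdot\nabla\cK g\,\de g .
\]
The usual bounds on the last integral by $\|g\|_K^2$ require $s$ derivatives of $b$ \cite{NRS,RSW}, and for $s>1$ a Lipschitz bound on $b$ does not suffice \cite{HRS}. Our field $b$ oscillates down to the scale $N^{-1/d}$, so these bounds lose a power of $N$ inside the Gr\"onwall exponential. We use the negative term to absorb the excess. Jiang, Qiao, Wu and Zhang \cite{JQWZ} also exploit this term, for Coulomb and super-Coulomb flows. The new point in our setting is that it controls the smoothed force at every location and scale where $\mu_t$ resembles $\bar u_t$. All other locations and scales are paid for by $\|g\|_K^2$.

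To deduce Theorem~\ref{t:main}, we truncate each dyadic block of $\mu_0^N-\nu$. The truncated sum is small in $\cB$, and the flow removes it. The remainder contains the holes and clusters, and it already has size $N^{-s/d}$ in $H^{-s}$. Theorem~\ref{t:stability} says that its size at most doubles.

\subsection{Examples of kernels satisfying Assumption~\ref{a:kernel}}

The coefficient of the constant mode affects neither $\sE$ nor the flow, so we may always take it positive.

\subsubsection{Inverse fractional Laplacian and Mat\'ern kernels}
For $s>\max\{1,d/2\}$, the assumption holds on every closed manifold for $(-\Delta)^{-s}$ on mean-zero functions, and for $(\kappa^2-\Delta)^{-s}$ with $\kappa>0$.

\subsubsection{Distance kernels on the sphere}
Let $M=\mathbb S^d$ and $K(x,y)=-|x-y|^q$, with $0<q<2$ and $d+q>2$. On spherical harmonics of degree $\ell\ge1$, the operator $\cK$ acts by a positive constant times $\Gamma(\ell-q/2)/\Gamma(\ell+d+q/2)$; see \cite{BSSW}. Stirling's expansion gives Assumption~\ref{a:kernel} with $s=(d+q)/2$.

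Take $q=1$, $d\ge2$ and $\nu$ uniform. Then \eqref{e:particles} is gradient ascent on $\sum_{i,j}|x_i-x_j|$. By Stolarsky's identity \cite{Sto}, $\sE$ is a constant multiple of the squared $L^2$ spherical cap discrepancy. Theorem~\ref{t:main} shows that uniform random points reach Beck's optimal order $N^{-\frac12-\frac1{2d}}$ \cite{Beck}, in root mean square, in time of order $N^{1-1/d}$.

\subsubsection{Analytic kernels}
Heat kernels, and the kernels $e^{\beta\langle x,y\rangle}$ on $\mathbb S^d$ with $\beta>0$ considered in \cite{LR}, are too smooth for Assumption~\ref{a:kernel}. They are covered by Theorem~\ref{t:analytic}.

\section{Random initial points: proof of Theorem~\ref{t:main} and Corollary~\ref{c:other}}\label{s:random}

In this section we assume Proposition~\ref{p:smooth} and Theorem~\ref{t:stability}. For a random function or measure $F$, write $\rms{F}_2=(\EE\|F\|_2^2)^{1/2}$ and $\rms{F}_K=(\EE\|F\|_K^2)^{1/2}$. Let $\widetilde P_k=\widetilde\eta(2^{-k}\Lambda)$, where $\widetilde\eta\in C_c^\infty((1/4,4))$ equals $1$ on $\operatorname{supp}\eta$. Put
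\[
\sigma_k=(2^{kd}/N)^{1/2}.
\]

\begin{lemma}[Truncation of the fluctuation]\label{l:trunc}
Let the initial points be independent with density $u_0\le2\nu$, and let $\xi=\mu_0^N-u_0$. For each $n\ge0$ with $\sigma_n\le1$, there is a random smooth mean-zero function $f^n$ such that $\|f^n\|_\cB\lesssim\sigma_n^{1/2}$ for every realization, and
\[
\rms{f^n}_2\lesssim\sigma_n,\qquad\rms{P_{\le n}\xi-f^n}_2\lesssim\sigma_n^2,\qquad\rms{\xi-f^n}_K\lesssim2^{-sn}\sigma_n .
\]
\end{lemma}

\begin{proof}
Let $\xi_k=P_k\xi$. By Lemma~\ref{l:kernel}, $\int|P_k(x,y)|^p\,\de y\lesssim2^{kd(p-1)}$. Taking $p=2$ gives $\rms{\xi_k}_2\lesssim\sigma_k$ for all $k$. If $\sigma_k\le1$, Rosenthal's inequality gives, for each $p\ge2$,
\[
\EE|\xi_k(x)|^p\le C_p\bigl(\sigma_k^p+\sigma_k^{2p-2}\bigr)\le2C_p\sigma_k^p .
\]
Set $\xi_k'=\xi_k\one_{\{|\xi_k|\le\sigma_k^{1/2}\}}$. Then $\EE|\xi_k-\xi_k'|^2\le2C_p\sigma_k^{p/2+1}$ pointwise. Since $p$ is arbitrary, $\rms{\xi_k-\xi'_k}_2\lesssim\sigma_k^{p_0}$ with $p_0=2+2s/d$.

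Let $\Pi_0$ denote subtraction of the mean, and define $f^n=\Pi_0\sum_{k\le n}\widetilde P_k\xi_k'$. The operators $P_j\widetilde P_k$ are uniformly bounded on $L^\infty$ and vanish for $|j-k|\ge3$. Hence $\|f^n\|_\cB\lesssim\sum_{k\le n}\sigma_k^{1/2}\lesssim\sigma_n^{1/2}$.

Next, $P_{\le n}\xi-f^n=\Pi_0\sum_{k\le n}\widetilde P_k(\xi_k-\xi_k')$. Summing geometric series gives both $L^2$ bounds, and also
\[
\rms{\xi-f^n}_K\lesssim\sum_{k\le n}2^{-sk}\sigma_k^{p_0}+\sum_{k>n}2^{-sk}\sigma_k\lesssim2^{-sn}\sigma_n ,
\]
because $p_0d/2>s>d/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $u_0=\nu$ in Lemma~\ref{l:trunc}. Choose $c_1\in(0,1]$ so that $\sigma_n\le c_1$ implies $\|f^n\|_\cB\le\varepsilon_0/2$. For such $n$, let $\nu+f_t$ be the smooth solution with $f_0=f^n$. Theorem~\ref{t:stability} gives
\begin{equation}\label{e:compare}
\rms{\mu^N_t-\nu-f_t}_K\lesssim2^{-sn}\sigma_n\qquad\text{for all }t\ge0 .
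\end{equation}

\emph{Upper bound.} Since $\sE$ is bounded, we may assume that $N$ is large enough to have $\sigma_0\le c_1$. Take the largest $n$ with $\sigma_n\le c_1$ and $2^{rn}\le1+t$. By \eqref{e:decay} and \eqref{e:compare},
\[
\rms{\mu^N_t-\nu}_K\lesssim\sigma_n\bigl(2^{-sn}+(1+t)^{-s/r}\bigr)\lesssim N^{-1/2}2^{-n(s-d/2)} .
\]
Since $2^n\asymp\min\{(1+t)^{1/r},N^{1/d}\}$, this is the upper bound in \eqref{e:main}.

\emph{Lower bound for every configuration.} We recall the classical argument. Choose $2N$ disjoint balls of radius $\ell\asymp N^{-1/d}$. At least $N$ of them contain no particle. Let $h$ be a sum of standard nonnegative bumps of height one on these empty balls. Then $\int h\,\de(\nu-\mu^N)\gtrsim1$, and $\|h\|_{H^s}\lesssim\ell^{-s}$ by interpolation between integer orders. Hence $\sE[\mu^N]\gtrsim N^{-2s/d}$.

\emph{Lower bound at time $t$.} As in \cite{LR}, we use a block that has not yet relaxed. By Weyl's law there is a constant $k_1$ such that, for $k\ge k_1$,
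\[
\rms{P_k\xi}_2^2=\frac1N\Bigl(\int (P_k^2)(x,x)\,\nu(x)\,\de x-\|P_k\nu\|_2^2\Bigr)\ge\frac{c\operatorname{tr}P_k^2-C}{N}\gtrsim\sigma_k^2 .
\]
Let $n=k+j$ with $j\ge1$, and suppose $\sigma_n\le c_1$. Then $P_kP_{\le n}=P_k$, so Lemma~\ref{l:trunc} and \eqref{e:persist} give
\[
\rms{P_kf_t}_2\ge c\sigma_k-C(\sigma_n^{1/2}+\omega_kt)\sigma_n .
\]
Combining this with $\|f_t\|_K\gtrsim2^{-sk}\|P_kf_t\|_2$ and \eqref{e:compare}, we find
\[
\rms{\mu_t^N-\nu}_K\ge2^{-sk}\sigma_k\Bigl(c_2-C2^{-j(s-d/2)}-C2^{jd/2}\omega_kt-C2^{jd/2}\sigma_n^{1/2}\Bigr),
\]
where $c_2>0$ and $C$ do not depend on $j$. Fix $j$ so that the first error is at most $c_2/4$. Let $k\ge k_1$ be the least index for which the second error is at most $c_2/4$. Then $2^{rk}\asymp1+t$.

If $\sigma_n\le c_1$ and the third error is also at most $c_2/4$, we obtain
\[
\EE\,\sE[\mu_t^N]\gtrsim2^{-2sk}\sigma_k^2\asymp N^{-1}(1+t)^{-(2s-d)/r}.
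\]
Otherwise $\sigma_n\gtrsim1$, so that $1+t\gtrsim N^{r/d}$. The right side of \eqref{e:main} is then comparable to $N^{-2s/d}$, and the bound for every configuration applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:other}]
For (1), we may again assume that $N$ is large. Take the largest $n$ with $\sigma_n\le c_1$, and compare $\mu^N_t$ with the smooth solution starting from $u_0+f^n$. This gives
\[
\rms{\mu^N_t-\nu}_K\lesssim N^{-s/d}+(1+t)^{-s/r},
\]
which proves the first claim. The second follows from Theorem~\ref{t:stability} with $\bar u_0=u_0$, since $\rms{\mu_0^N-u_0}_K^2\lesssim N^{-1}$.

For (2), call the targets $\nu_0,\dots,\nu_J$. All constants are uniform along the segment from $u_0$ to $\nu$. We can therefore choose $J$ with $\|\nu_j-\nu_{j-1}\|_\cB\le\varepsilon_0$. Let $z_j$ be the value of $\rms{\mu^N-\nu_j}_K$ at the end of stage $j$. Theorem~\ref{t:main} gives $z_0\le CN^{-s/d}$. Theorem~\ref{t:stability} and \eqref{e:decay}, with target $\nu_j$ and $\bar u_0=\nu_{j-1}$, give $z_j\le2z_{j-1}+CN^{-s/d}$. Iterating $J$ times completes the proof.
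\end{proof}

\section{A commutator estimate with dissipation: proof of Theorem~\ref{t:stability}}\label{s:commutator}

\subsection{Preliminaries}

Let $\mu$ be a probability measure, and let $\bar u$ be a probability density with $\nu/2\le\bar u\le2\nu$. Set
\[
g=\mu-\bar u,\qquad v_k=\nabla\cK P_kg,\qquad v_{\le k}=\sum_{l\le k}v_l .
\]
Assume that $v_{\le k}$ converges uniformly on $\operatorname{supp}\mu$ to a field $v$, and write
\[
G=\|g\|_K,\qquad D=\|v\|_{L^2(\mu)} .
\]

\begin{proposition}[Commutator estimate]\label{p:comm}
Let $b=\sum_{j\ge0}b_j$, where the vector fields $b_j$ satisfy $\|b_j\|_{C^i}\le C_i2^{j(i-1)}\beta_j$ for all $i\ge0$, and $\beta:=\sum_j\beta_j<\infty$. Then
\begin{equation}\label{e:comm}
\Bigl|\sum_k\int b\cdot v_k\,\de g\Bigr|\lesssim\beta G^2+\Bigl(\sum_j2^{rj}\beta_j^2\Bigr)^{1/2}GD .
\end{equation}
\end{proposition}

We first introduce a local measure of the size of $g$ at scale $2^{-k}$. Embed $M$ smoothly in a Euclidean space, so that $|x-y|\asymp\dist(x,y)$. Let $W_k$ be the operator with kernel
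\[
w_k(x,y)=2^{kd}\bigl(1+4^k|x-y|^2\bigr)^{-(d+1)/2}.
\]
It is uniformly bounded on $L^2$, and $|\nabla_y^iw_k|\le C_i2^{ki}w_k$. Fix $\kappa>0$ with $\kappa|\Delta_yw_k|\le\frac124^kw_k$ for all $k\ge0$, and fix an integer $m>s$. Define
\[
Q_k=(1-\kappa4^{-k}\Delta)^{-m},\qquad\gamma_k=W_k|Q_kg|,\qquad q_k=\|Q_kg\|_2 .
\]
Note that $Q_k$ preserves positivity, and that $Q_k^{-1}$ is a differential operator of order $2m$.

\begin{lemma}\label{l:gamma}
The following bounds hold.
\begin{enumerate}
\item[(a)] $\|\gamma_k\|_2\lesssim q_k$, $\|\gamma_k\|_\infty\lesssim2^{kd/2}q_k$, and $\sum_k2^{-2sk}q_k^2\lesssim G^2$.
\item[(b)] $\gamma_k(x)\asymp\gamma_k(y)$ whenever $\dist(x,y)\le2^{1-k}$.
\item[(c)] If $|\nabla^ih|\le2^{ki}w_k(x,\cdot)$ for $0\le i\le2m$, then $|\int h\,\de g|\lesssim\gamma_k(x)$. In particular,
\begin{equation}\label{e:vk}
|\nabla^iv_k|\le C_i2^{k(i+1-2s)}\gamma_k\qquad(i\ge0).
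\end{equation}
\item[(d)] $W_k\mu+W_k|Q_jg|\lesssim1+\gamma_k$ for all $j\ge k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last bound in (a) follows from $\sum_k2^{-2sk}(1+\kappa4^{-k}\lambda)^{-2m}\lesssim(1+\lambda)^{-s}$. The rest of (a), and (b), follow from the form of $w_k$.

For (c), write $\int h\,\de g=\int(Q_k^{-1}h)\,Q_kg$. Applying this to the kernel of $\nabla^{i+1}\cK P_k$ gives \eqref{e:vk}, by Lemma~\ref{l:kernel}.

By (c), $W_k\mu=W_k\bar u+W_kg\lesssim1+\gamma_k$. For $j\ge k$ we have $(1-\kappa4^{-j}\Delta_y)w_k\ge w_k/2$. Positivity of the resolvent then gives $Q_j[w_k(x,\cdot)]\le2^mw_k(x,\cdot)$. Therefore
\[
W_k|Q_jg|\le W_kQ_j(\mu+\bar u)\le2^mW_k(\mu+\bar u)\lesssim1+\gamma_k .\qedhere
\]
\end{proof}

Write $\cK P_k=2^{-2sk}T_k$. The kernel $T_k$ is symmetric and is covered by Lemma~\ref{l:kernel}. For a vector field $h$, let $(T_k)_h=(h(x)\cdot\nabla_x+h(y)\cdot\nabla_y)T_k$. Symmetrization gives
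\begin{equation}\label{e:sym}
\int h\cdot v_k\,\de g=\frac{2^{-2sk}}2\iint(T_k)_h\,\de g\,\de g
=\frac{2^{-2sk}}2\iint\bigl[(Q_k^{-1}\otimes Q_k^{-1})(T_k)_h\bigr]\,(Q_kg\otimes Q_kg).
\end{equation}

\subsection{The dissipation controls the force where $\gamma_k$ is small}

Define
\[
A_k=\sum_{i=0}^{2m}2^{-ki}|\nabla^iv_{\le k}|,\qquad A_k^*(x)=\sup_{B(x,2^{-k})}A_k .
\]
Fix $k_0\ge0$ so that $2^{1-k_0}$ is smaller than the injectivity radius.

\begin{lemma}[Local coercivity]\label{l:coercive}
There is $\delta_0\in(0,1]$ such that, for all $k\ge k_0$,
\[
\bigl\|A_k^*\one_{\{\gamma_k\le\delta_0\}}\bigr\|_2\lesssim D+2^{-k(s-1)}G .
\]
\end{lemma}

\begin{proof}
Fix $x$ with $\gamma_k(x)\le\delta_0\le1$, and put $B=B(x,2^{-k})$ and $A=A_k^*(x)$. Let
\[
F_0(x)=\sum_{l\le k}2^{(l-k)(2m+1)}2^{l(1-2s)}\gamma_l(x).
\]
Use normal coordinates at $x$. By \eqref{e:vk} and Lemma~\ref{l:gamma}(b), every derivative of $v_{\le k}$ of order $i\ge2m+1$ is at most $C_i2^{ki}F_0(x)$ on $B$.

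Let $\zeta\ge0$ be a cutoff supported in $B$, equal to $1$ on the ball of half the radius, with $|\nabla^i\zeta|\le C_i2^{ki}$. Put $h=\zeta v_{\le k}$. Rescale $B$ to the unit ball, and apply Taylor's formula and the equivalence of norms on polynomials of degree at most $2m$. Since $\bar u\gtrsim1$, we get
\begin{equation}\label{e:taylor}
A^2\lesssim2^{kd}\int h\cdot v_{\le k}\,\bar u+F_0(x)^2 .
\end{equation}

Suppose that $A>F_0(x)$. Then $|\nabla^ih|\le C_i2^{ki}A$ for every $i$. Since $\mu=\bar u+g$,
\begin{equation}\label{e:four}
\int h\cdot v_{\le k}\,\bar u=-\int h\cdot v_{\le k}\,\de g+\int h\cdot v\,\de\mu-\sum_{l>k}\int h\cdot v_l\,\bar u-\sum_{l>k}\int h\cdot v_l\,\de g .
\end{equation}
We estimate the four terms after multiplication by $2^{kd}$.

The first is at most $C\delta_0A^2$, by Lemma~\ref{l:gamma}(c). Since $2^{kd}\mu(B)\lesssim1$ by Lemma~\ref{l:gamma}(d), the second is at most $CAF_1(x)$. By \eqref{e:vk}, the third is at most $CAF_2(x)$. Here
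\[
F_1(x)=\Bigl(2^{kd}\int_{B(x,2^{-k})}|v|^2\,\de\mu\Bigr)^{1/2},\qquad
F_2(x)=\sum_{l>k}2^{l(1-2s)}W_k\gamma_l(x).
\]

For the fourth term, note that $h/(2^kA)$ is $l$-regular for each $l>k$, in the sense of Appendix~\ref{s:appendix}. The kernel $(T_l)_h(y,z)$ is supported where $y\in B$ or $z\in B$. On that set, the function $\theta=2^{-kd}w_k(x,\cdot)\le1$ satisfies $\theta(y)\theta(z)\gtrsim(1+2^l|y-z|)^{-d-1}$. Lemma~\ref{l:kernel}, with decay exponent $2d+2$, and \eqref{e:sym} therefore bound the fourth term by $CAF_3(x)$, where
\[
F_3=2^k\sum_{l>k}2^{-2sl}I_l,\qquad
I_l(x)=2^{kd}\iint\theta(y)\theta(z)\,w_l(y,z)\,|Q_lg(y)|\,|Q_lg(z)|\,\de y\,\de z .
\]

None of these constants depends on $\delta_0$. Choose $\delta_0$ small enough to absorb the first term in \eqref{e:taylor}. Including the case $A\le F_0(x)$, we conclude that
\[
A_k^*\lesssim F_0+F_1+F_2+F_3\qquad\text{on }\{\gamma_k\le\delta_0\}.
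\]

It remains to take $L^2$ norms. Fubini's theorem gives $\|F_1\|_2\lesssim D$. Since $\|\gamma_l\|_2\lesssim2^{sl}G$ and $0<s-1<2m+1$, we have $\|F_0\|_2+\|F_2\|_2\lesssim2^{-k(s-1)}G$.

We bound $F_3$ in two ways. Using $w_l\le2^{ld}$ and Lemma~\ref{l:gamma}(d),
\[
I_l\le2^{(l-k)d}(W_k|Q_lg|)^2\lesssim2^{(l-k)d}\qquad\text{on }\{\gamma_k\le\delta_0\}.
\]
As $2s>d$, this gives $F_3\lesssim2^{k(1-2s)}$ on that set. On the other hand, bounding $\theta(z)$ by $1$ and integrating first in $x$ gives $\int I_l\lesssim q_l^2$. Thus $\int F_3\lesssim2^kG^2$. Multiplying the two bounds yields
\[
\|F_3\one_{\{\gamma_k\le\delta_0\}}\|_2^2\lesssim2^{-2k(s-1)}G^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:comm}}

By Lemma~\ref{l:kernel} and the first identity in \eqref{e:sym},
\begin{equation}\label{e:crude}
\Bigl|\int b_j\cdot v_k\,\de g\Bigr|\lesssim2^{k(d-2s)}\beta_j .
\end{equation}
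The double series in $j$ and $k$ therefore converges absolutely, and \eqref{e:comm} holds if $G$ exceeds a fixed positive constant. So we may assume that $G$ is small enough to have $\gamma_{k_0}\le\delta$ everywhere. Here $\delta>0$ is a constant chosen, by Lemma~\ref{l:gamma}(b), so that the $2^{-k}$-neighborhood of $\{\gamma_k\le\delta\}$ lies in $\{\gamma_k\le\delta_0\}$ for every $k$.

\emph{The terms with $j<k$.} The field $\beta^{-1}\sum_{j<k}b_j$ is $k$-regular. By \eqref{e:sym} and Lemma~\ref{l:kernel}, these terms contribute at most
\[
C\beta\sum_k2^{-2sk}q_k^2\lesssim\beta G^2 .
\]

\emph{The terms with $j\ge k$.} Their sum is $\sum_j\int b_j\cdot v_{\le j}\,\de g$. By the Leibniz rule,
\begin{equation}\label{e:high}
\Bigl|\int b_j\cdot v_{\le j}\,\de g\Bigr|=\Bigl|\int Q_j^{-1}(b_j\cdot v_{\le j})\,Q_jg\Bigr|\lesssim2^{-j}\beta_j\int A_j|Q_jg| .
\end{equation}
We claim that
\begin{equation}\label{e:claim}
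\int A_j|Q_jg|\lesssim D\sum_{k\le j}q_k+2^jG^2 .
\end{equation}
For $j\le k_0$ this follows from \eqref{e:vk}, so let $j>k_0$. By \eqref{e:vk},
\[
A_l\le A_{l-1}+C2^{l(1-2s)}\gamma_l .
\]
At each point $x$, iterate this inequality from $j$ down to the largest $k\in[k_0,j]$ with $\gamma_k(x)\le\delta$. Such an index exists because $\gamma_{k_0}\le\delta$. We obtain
\begin{equation}\label{e:stop}
A_j\le A_j\one_{\{\gamma_j\le\delta\}}+\sum_{k_0\le k<j}A_k\one_{\{\gamma_k\le\delta<\gamma_{k+1}\}}+C\sum_{k_0<k\le j}2^{k(1-2s)}\gamma_k\one_{\{\gamma_k>\delta\}} .
\end{equation}

We integrate each term against $|Q_jg|$. By Lemma~\ref{l:coercive}, the first term contributes at most $Cq_j(D+2^{-j(s-1)}G)$.

For the others, let $F\ge0$ and $k\le j$, and put $F^*(x)=\sup_{B(x,2^{-k})}F$. Then $F\lesssim W_kF^*$, so Lemma~\ref{l:gamma}(d) gives
\[
\int F|Q_jg|\lesssim\int F^*\,W_k|Q_jg|\lesssim\int F^*(1+\gamma_k).
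\]
On the $2^{-k}$-neighborhood of $\{\gamma_k\le\delta<\gamma_{k+1}\}$, we have $\gamma_k\le\delta_0$ and $1+\gamma_k\lesssim\gamma_{k+1}$. Hence, by Lemma~\ref{l:coercive},
\[
\int A_k\one_{\{\gamma_k\le\delta<\gamma_{k+1}\}}|Q_jg|\lesssim\int A_k^*\one_{\{\gamma_k\le\delta_0\}}\gamma_{k+1}\lesssim q_{k+1}\bigl(D+2^{-k(s-1)}G\bigr).
\]
On the $2^{-k}$-neighborhood of $\{\gamma_k>\delta\}$, we have $1+\gamma_k\lesssim\gamma_k$. Hence
\[
\int\gamma_k\one_{\{\gamma_k>\delta\}}|Q_jg|\lesssim q_k^2 .
\]
Since $q_k\lesssim2^{sk}G$, the contributions that do not contain $D$ add up to at most $C\sum_{k\le j}2^kG^2$. This proves \eqref{e:claim}.

Finally, the sequence $\bigl(2^{-sj}\sum_{k\le j}q_k\bigr)_j$ has $\ell^2$ norm at most $CG$, by Lemma~\ref{l:gamma}(a) and Young's convolution inequality. Insert \eqref{e:claim} into \eqref{e:high}, sum in $j$, and apply the Cauchy--Schwarz inequality. This gives \eqref{e:comm}. \qed

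\subsection{Proof of Theorem~\ref{t:stability}}

We use the notation above at each time, with $g=\mu_t-\bar u_t$. Let $b=\nabla\cK f_t$ and $b_j=\nabla\cK P_jf_t$, so that $V_t=v+b$. By \eqref{e:bern}, the fields $b_j$ satisfy the hypothesis of Proposition~\ref{p:comm} with $\beta_j=\omega_j\|P_jf_t\|_\infty$. Moreover,
\[
\sum_j2^{rj}\beta_j^2=\sum_j\beta_j\|P_jf_t\|_\infty\lesssim\beta .
\]

The operator $\cK P_{\le n}$ has finite rank, so the weak formulation gives
\[
\frac{\de}{\de t}\frac12\langle g,\cK P_{\le n}g\rangle=-\int v_{\le n}\cdot v\,\de\mu_t-\int b\cdot v_{\le n}\,\de g .
\]
Integrate in time and let $n\to\infty$, using admissibility and \eqref{e:crude}. We find that $G^2$ is locally absolutely continuous, and that almost everywhere
\[
\frac{\de}{\de t}\frac{G^2}2\le-D^2+C\beta G^2+C\beta^{1/2}GD\le C'\beta G^2 .
\]
By \eqref{e:besov}, $\int_0^\infty\beta\,\de t\lesssim\varepsilon_0$. Gr\"onwall's inequality gives $G(t)\le e^{C\varepsilon_0}G(0)$, and it remains to decrease $\varepsilon_0$. \qed

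\section{Smooth solutions near the target: proof of Proposition~\ref{p:smooth}}\label{s:smooth}

Keep the notation $b$, $b_j$, $\beta_j$, $\beta$ of the preceding proof. Since $s>1$, the operator $\nabla\cK$ maps $C^i$ boundedly into $C^{i+1}$ for each $i\ge0$. The usual iteration along characteristics therefore gives a smooth local solution. It continues as long as $\|f_t\|_\infty$ stays bounded, because the estimate for each successive $C^i$ norm is linear in that norm. Mass is conserved, so $f_t$ has mean zero.

Let $[0,t_*]$ be an interval on which the solution exists and $\nu/2\le\bar u_t\le2\nu$. The constants below do not depend on $t_*$.

\subsection{Energy and entropy}

Put $\rho=\|f_t\|_K$ and $Z=\sup_{t\le t_*}\|f_t\|_2$. We may assume $\rho>0$, since the solution is stationary once $\rho$ vanishes. As $\|b\|_2\asymp\|f_t\|_{H^{1-2s}}$, the energy identity and Sobolev interpolation give
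\[
-\frac{\de}{\de t}\rho^2=2\int|b|^2\bar u_t\gtrsim\|b\|_2^2,\qquad
\|b\|_2\gtrsim\rho^{2-1/s}Z^{-1+1/s}.
\]
Hence $-\frac{\de}{\de t}(\rho/Z)^2\gtrsim(\rho/Z)^{4-2/s}$ and $-\frac{\de}{\de t}\rho^{1/s}\gtrsim\|b\|_2Z^{-1+1/s}$. Integrating, we get
\begin{equation}\label{e:loj}
\rho\lesssim Z(1+t)^{-s/r},\qquad\int_0^{t_*}\|b\|_2\,\de t\lesssim\|f_0\|_2^{1/s}Z^{1-1/s}.
\end{equation}

The relative entropy $H=\int\bar u_t\log(\bar u_t/\nu)$ is comparable to $\|f_t\|_2^2$. It satisfies
\[
\frac{\de H}{\de t}=-\int\nu\,\nabla(f_t/\nu)\cdot b=\int f_t\,\Delta\cK f_t+\int f_t\,\nabla\log\nu\cdot b\le CZ\|b\|_2 ,
\]
because $\Delta\cK\le0$. With \eqref{e:loj}, this gives $Z^2\lesssim\|f_0\|_2^2+\|f_0\|_2^{1/s}Z^{2-1/s}$. Therefore
\begin{equation}\label{e:L2}
Z+\int_0^{t_*}\|b\|_2\,\de t\lesssim\|f_0\|_2\lesssim\varepsilon .
\end{equation}

\subsection{Uniform Besov bounds}

Let $\cA=\Lambda^2\cK$ and $\cR F=\nu\cK F+\nabla\nu\cdot\nabla\cK F$. The equation reads
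\begin{equation}\label{e:pert}
\partial_tf=\dive(fb)-\nu\cA f+\cR f .
\end{equation}
Fix $k$. For $\tau\ge0$, we freeze the coefficient $\nu$ at the point of evaluation and define
\[
(T^\tau F)(x)=\bigl(e^{-\tau\nu(x)\cA}P_kF\bigr)(x).
\]
By Assumption~\ref{a:kernel}(1) and the positivity of $\nu$, there is $c>0$ such that the operators $e^{c\omega_k\tau}T^\tau$ are covered by Lemma~\ref{l:kernel}, uniformly in $k$ and $\tau$. The same holds with $\widetilde P_k$ in place of $P_k$. Thus $\|T^\tau F\|_\infty\lesssim e^{-c\omega_k\tau}\|P_kF\|_\infty$.

Fix $t\le t_*$ and set $h_{t'}=T^{t-t'}f_{t'}$ for $0\le t'\le t$. Then $h_t=P_kf_t$. Writing $T=T^{t-t'}$ and using \eqref{e:pert}, we have
\begin{equation}\label{e:transport}
(\partial_{t'}-b\cdot\nabla)h=-T_bf+[\nu,T]\cA f+T\cR f ,
\end{equation}
where $T_bF=b\cdot\nabla TF-T\dive(Fb)$. Up to the common factor $Ce^{-c\omega_k(t-t')}$, the dyadic pieces of the right side satisfy
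\begin{align*}
\|T_{b_j}P_lf\|_\infty&\le\bigl(2^{-|k-j|}+2^{-|k-l|}\bigr)\beta_j\|P_lf\|_\infty,\\
\|[\nu,T]\cA P_lf\|_\infty&\le2^{-k}\min\{1,4^{k-l}\}\beta_l,\\
\|T\cR P_lf\|_\infty&\le2^{-l}\min\{1,4^{l-k}\}\beta_l .
\end{align*}
The first bound is Lemma~\ref{l:dyadic}. The second follows from \eqref{e:orth}, because $2^k(\nu(x)-\nu(y))T(x,y)$ is $k$-adapted and $\|\cA P_lf\|_\infty\lesssim\beta_l$. For the third, use $\|\cR P_lf\|_{C^i}\lesssim2^{l(i-1)}\beta_l$ and the factorization \eqref{e:factor}.

Integrating \eqref{e:transport} along characteristics now gives
\begin{equation}\label{e:duhamel}
\|P_kf_t\|_\infty\lesssim e^{-c\omega_kt}\|P_kf_0\|_\infty+\int_0^te^{-c\omega_k(t-t')}R_k(t')\,\de t',
\end{equation}
where the functions $R_k\ge0$ do not depend on $t$ and satisfy
\[
\sum_kR_k\lesssim\beta\|f\|_\cB+\sum_l(l+1)2^{-l}\beta_l .
\]

Put $\mathcal X=\sup_{t\le t_*}\|f_t\|_\cB$ and $\mathcal Y=\int_0^{t_*}\beta\,\de t$. In \eqref{e:duhamel}, take first the supremum in $t$, and then the integral against $\omega_k\,\de t$. Summing in $k$, we obtain
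\[
\mathcal X+\mathcal Y\le C\varepsilon+C\mathcal X\mathcal Y+C\sum_l(l+1)2^{-l}\int_0^{t_*}\beta_l\,\de t .
\]
For a sufficiently large constant $l_0$, the terms with $l>l_0$ contribute at most $\mathcal Y/2$. For $l\le l_0$ we have $\beta_l\lesssim\|b\|_2$, since only finitely many nonconstant modes are involved. By \eqref{e:L2},
\[
\mathcal X+\mathcal Y\le C_*\varepsilon+C_*\mathcal X\mathcal Y
\]
for some constant $C_*\ge1$.

Both $\mathcal X$ and $\mathcal Y$ are continuous in $t_*$, and their sum starts at $\varepsilon$. If $\varepsilon_0$ is small, the last inequality forces $\mathcal X+\mathcal Y\le2C_*\varepsilon$. It then also gives $|f_t|\le\nu/4$, which improves the assumed bounds on $\bar u_t$. Hence the solution is global and satisfies \eqref{e:besov}. Estimate \eqref{e:decay} follows from \eqref{e:loj} and \eqref{e:L2}.

\subsection{Persistence of dyadic blocks}

Applying $P_k$ to the equation gives
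\[
(\partial_t-b\cdot\nabla)P_kf=-(P_k)_bf+P_k\dive(\nu\nabla\cK f).
\]
By Lemma~\ref{l:kernel} and Schur's test, $\|(P_k)_bf\|_2\lesssim\|b\|_{C^1}\|f\|_2\lesssim\beta\|f\|_2$. The operator $\dive(\nu\nabla\cK\,\cdot)$ maps $L^2$ into $H^r$, so the last term has $L^2$ norm at most $C\omega_k\|f\|_2$. Testing against $P_kf$ and using $\|\dive b\|_\infty\lesssim\beta$, we get
\[
\Bigl|\frac{\de}{\de t}\|P_kf\|_2\Bigr|\lesssim(\beta+\omega_k)\|f\|_2\qquad\text{for almost every }t .
\]
Together with \eqref{e:besov} and \eqref{e:L2}, this proves \eqref{e:persist}. \qed

\section{Analytic kernels: proof of Theorem~\ref{t:analytic}}\label{s:analytic}

We show that a Gram matrix stays close to its initial value, as in the analysis of wide neural networks \cite{DZPS}. A quadratic form takes over the role that the entropy plays in \cite{LR}.

Let $L=N^{2\alpha}$. For indices with $0<\lambda_n,\lambda_{n'}\le L^2$, set
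\[
y_n=\int\phi_n\,\de(\mu^N_t-\nu),\qquad
\mathsf G_{nn'}=\int\nabla\phi_n\cdot\nabla\phi_{n'}\,\de\mu_t^N,\qquad
\mathsf A=\operatorname{diag}(a_n).
\]
The number of these indices and the $C^2$ norms of the eigenfunctions grow at most polynomially in $L$. Below, $p$ denotes a sufficiently large exponent depending only on $d$. The modes with $\lambda_n>L^2$ contribute $O(e^{-cL})$ to $K$ in $C^1$. With $S^2=N^{-1}\sum_i|\dot x_i|^2=-\frac{\de}{\de t}\sE$, we therefore have
\[
\dot y=-\mathsf G\mathsf Ay+O(e^{-cL}),\qquad
2\sE=y\cdot\mathsf Ay+O(e^{-cL}),\qquad
\|\dot{\mathsf G}\|\lesssim L^pS .
\]
Also, $\EE\,\mathsf G(0)\ge(\lambda_1\min\nu)I$. By Chebyshev's inequality, with probability at least $1-CL^pN^{-1/2}$,
\[
|y(0)|+\|\mathsf G(0)-\EE\,\mathsf G(0)\|+\sE[\mu_0^N]^{1/2}\le N^{-1/4}.
\]
Take $\alpha=1/(32p)$ and $N$ large, and work on this event.

Let $t_*\le e^{N^\alpha}$ be maximal such that $\int_0^{t_*}S\,\de t\le N^{-1/8}$. On $[0,t_*]$ we have $\mathsf G\ge cI$. The quantity $\Phi=y\cdot\mathsf G^{-1}y\ge0$ satisfies
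\[
\dot\Phi\le-4\sE+Ce^{-cL}+CL^pS\,\Phi .
\]
Since $L^p\int_0^{t_*}S\le1$, Gr\"onwall's inequality gives
\[
\int_0^{t_*}\sE\,\de t\lesssim N^{-1/2}+t_*e^{-cL}\lesssim N^{-1/2}.
\]
Integration by parts shows that $\int_0^{t_*}(1+t)S^2\,\de t\le\sE[\mu_0^N]+\int_0^{t_*}\sE\,\de t$. By the Cauchy--Schwarz inequality,
\[
\int_0^{t_*}S\,\de t\le CN^{-1/4}\sqrt{\log(1+t_*)}\le C'N^{-1/4+\alpha/2}<N^{-1/8}.
\]
Thus $t_*=e^{N^\alpha}$. Since $\sE$ is nonincreasing, $\min\{t,t_*\}\,\sE[\mu^N_t]\le CN^{-1/2}\le1$ for all $t>0$. \qed

\appendix

\section{Auxiliary lemmas in harmonic analysis}\label{s:appendix}

A smooth kernel $T$ is called \emph{$k$-adapted} if, for all $i,j,n\ge0$,
\[
|\nabla_x^i\nabla_y^jT(x,y)|\le C_{ijn}2^{k(d+i+j)}\bigl(1+2^k\dist(x,y)\bigr)^{-n}.
\]
A vector field $b$ is called \emph{$k$-regular} if $\|b\|_{C^i}\le C_i2^{k(i-1)}$ for all $i\ge1$. In both definitions the constants are uniform over the family considered. We write
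\[
T_b(x,y)=\bigl(b(x)\cdot\nabla_x+b(y)\cdot\nabla_y\bigr)T(x,y).
\]
This is the kernel of the operator $F\mapsto b\cdot\nabla TF-T\dive(Fb)$.

\begin{lemma}[Kernel bounds]\label{l:kernel}
Let $\psi$ range over a bounded family of smooth functions supported in $[1/4,4]$, and let $T=\psi(2^{-k}\Lambda)$. Then $T$ is $k$-adapted, and so is $T_b$ for every $k$-regular field $b$. For any $C^1$ field $b$,
\[
|T_b(x,y)|\le C_n\|b\|_{C^1}2^{kd}\bigl(1+2^k\dist(x,y)\bigr)^{-n}.
\]
The same holds for $T(x,y)=\psi_x(2^{-k}\Lambda)(x,y)$, where $\psi_x$ depends smoothly on $x$ with uniform bounds.
\end{lemma}

\begin{proof}
We use the following form of the semiclassical functional calculus; see \cite[Theorem~14.9]{Zw} and \cite[Proposition~2.1]{BGT}. For $\varphi\in C_c^\infty(\mathbb R)$, the operator $\varphi(-h^2\Delta)$ is a semiclassical pseudodifferential operator of order $-\infty$. Its kernel is thus $O(h^\infty)$ in $C^\infty$ away from the diagonal. In a chart, up to a smooth density factor and an $O(h^\infty)$ error, the kernel equals
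\[
h^{-d}\,\Theta_h\bigl(x,(x-y)/h\bigr),
\]
where $\Theta_h$ is smooth in the first variable and Schwartz in the second, uniformly in $h$.

Take $h=2^{-k}$. It follows that the kernel and its image under $\partial_x+\partial_y$ are both $k$-adapted in charts. By the uniform boundedness principle, these bounds are uniform over bounded families of $\varphi$ with a common compact support. Since $h^2\Lambda^2=h^2-h^2\Delta$, they apply to $T$. The claims about $T_b$ now follow from
\[
T_b=(b(x)-b(y))\cdot\partial_xT+b(y)\cdot(\partial_x+\partial_y)T .
\]
A derivative that falls on the parameter of $\psi_x$ produces another kernel of the same type, which proves the last statement.
\end{proof}

We record three consequences. Let $F$ be a function with $F=\widetilde P_lF$. Then
\begin{equation}\label{e:bern}
\|F\|_{C^i}\lesssim2^{li}\|F\|_\infty,\qquad\|\cK F\|_{C^i}\lesssim2^{l(i-2s)}\|F\|_\infty,\qquad\|\Lambda^{-2}F\|_\infty\lesssim4^{-l}\|F\|_\infty .
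\end{equation}
If $U$ is any $k$-adapted kernel, writing $F=\Lambda^2\Lambda^{-2}F$ and integrating by parts gives
\begin{equation}\label{e:orth}
\|UF\|_\infty\lesssim\min\{1,4^{k-l}\}\|F\|_\infty .
\end{equation}
Finally, dividing $\psi_x(\lambda)$ by $\lambda^2$ shows that every $T$ in Lemma~\ref{l:kernel} factors as
\begin{equation}\label{e:factor}
T=4^{-k}T'\Lambda^2,
\end{equation}
where $T'$ is of the same type.

The next lemma is a manifold version of a standard transport commutator estimate; compare \cite[Chapter~2]{BCD}.

\begin{lemma}[Dyadic commutator]\label{l:dyadic}
Let $T$ be as in Lemma~\ref{l:kernel}. Suppose that $\|b\|_{C^i}\le C_i2^{j(i-1)}$ for all $i\ge0$, and that $F=\widetilde P_lF$. Then
\[
\|T_bF\|_\infty\lesssim\bigl(2^{-|k-j|}+2^{-|k-l|}\bigr)\|F\|_\infty .
\]
\end{lemma}

\begin{proof}
If $j\ge k$, then $\|T_bF\|_\infty\lesssim2^k\|b\|_\infty\|F\|_\infty\lesssim2^{k-j}\|F\|_\infty$. If $j<k\le l$, then $b$ is $k$-regular, and \eqref{e:orth} applies to $U=T_b$.

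If $j,l<k$, put $\mathcal DF=\dive(Fb)$. By \eqref{e:factor},
\[
T_b=4^{-k}\bigl(T'_b\Lambda^2-T'[\Lambda^2,\mathcal D]\bigr).
\]
The third-order derivatives of $F$ cancel in the commutator. Hence
\[
\|[\Lambda^2,\mathcal D]F\|_\infty\lesssim\sum_{i=0}^2\|b\|_{C^{3-i}}\|F\|_{C^i}\lesssim(4^j+4^l)\|F\|_\infty .
\]
Since $T'$ and $T'_b$ are bounded on $L^\infty$, we get $\|T_bF\|_\infty\lesssim(4^{j-k}+4^{l-k})\|F\|_\infty$.
\end{proof}

\section{Solutions of the particle system}

\begin{lemma}\label{l:particles}
From any distinct initial points, \eqref{e:particles} has a global $C^1$ solution. If $s\le(d+1)/2$, the points remain distinct. The empirical measure of every such solution is admissible. If $s>(d+1)/2$, every weak solution of \eqref{e:flow} is admissible.
\end{lemma}

\begin{proof}
Write $K=\sum_k2^{-2sk}T_k$, as in Section~\ref{s:commutator}. If $s>(d+1)/2$, this series converges in $C^1(M\times M)$. Admissibility follows, and Peano's theorem on the compact manifold $M^N$ gives global existence.

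Now let $q=2s-d\in(0,1]$. The series converges smoothly away from the diagonal. On the diagonal, symmetry and Lemma~\ref{l:kernel} give, for every smooth field $b$,
\[
2\,b(x)\cdot(\nabla_xT_k)(x,x)=b\cdot\nabla\bigl[T_k(x,x)\bigr]=(T_k)_b(x,x)=O(2^{kd}).
\]
Thus the right side of \eqref{e:particles} is continuous on the set of distinct configurations. There it is the locally uniform limit of $-\nabla\cK P_{\le n}(\mu^N-\nu)(x_i)$. This gives local existence and admissibility.

It remains to exclude collisions; compare \cite{RSW} for $\mathbb R^d$. Near the diagonal,
\[
K(x,y)=-c\dist(x,y)^q+R(x,y),\qquad c>0,\quad R\in C^1 .
\]
For $c_0\Lambda^{-2s}$ this follows from $\Lambda^{-2s}=\Gamma(s)^{-1}\int_0^\infty t^{s-1}e^{-t}e^{t\Delta}\,\de t$ and the short-time expansion of the heat kernel. The rest of $K$ is $C^1$, by Assumption~\ref{a:kernel}(2) and Lemma~\ref{l:kernel}.

Suppose that the maximal time $t_*$ is finite. The energy identity gives $\int_0^{t_*}|\dot x_i|^2\,\de t<\infty$, so all positions converge as $t\to t_*$. Some point is then the limit of at least two particles; let $I$ be the set of all particles converging to it. In a chart around this point, for $i\in I$,
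\[
\dot x_i=\frac{cq}N\sum_{j\in I\setminus\{i\}}\dist(x_i,x_j)^{q-2}(x_i-x_j)+z+o(1),
\]
where the vector $z$ does not depend on $i$. Let $\bar x$ be the mean of these points and $\mathcal V=\sum_{i\in I}|x_i-\bar x|^2$. Then, near $t_*$,
\[
\dot{\mathcal V}\ge c_N\mathcal V^{q/2}-o(\mathcal V^{1/2})>0 .
\]
This contradicts $\mathcal V\to0$.
\end{proof}

\end{document}
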